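# Aging for the Glauber dynamics of $p$-spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Glauber dynamics of the Ising $p$-spin glass, including its Metropolis and heat-bath versions, ages on exponential time scales when $p$ is large. For fixed $p$ and $N\to\infty$, the two-time overlap obeys the arcsine law of Bouchaud's trap model, up to an error that vanishes as $p\to\infty$. If $p$ grows with $N$, however slowly, the arcsine law is exact. The clock process then converges to a stable subordinator, which determines the overlaps at all times.

## 1. Introduction

We study here the single spin-flip dynamics of a mean-field spin glass. We show that on exponentially long time scales it behaves as a trap model, although no traps are written into its jump rates.

Ben Arous, Cabezas, Černý and Royfman [5] developed a general theory of trapped random walks, which are time changes of a simple random walk by a random "clock". Their aim was to reach models whose traps are made by the medium itself. They also suggested that when the underlying walk is transient, an anomalous clock should as a rule be a stable subordinator. Černý and Wassmer [16] confirmed this for i.i.d. landscapes on $\mathbb Z^d$. For random walk on high-dimensional critical percolation clusters, the scaling limit has now been found as well [10, 15].

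The oldest motivation of the subject is of a different kind. Bouchaud [11, 12] proposed the trap model as a description of the dynamics of spin glasses. After a long time $t$, the system should sit in a well whose lifetime is comparable to $t$, and it should forget that well on leaving it. The probability of finding it in the same state at times $t$ and $(1+\theta)t$ should then be a nontrivial function of $\theta$, given by the generalized arcsine law. This is what is meant by aging.

This prediction has been proved after simplifying either the dynamics or the Hamiltonian. In the *random hopping time* dynamics, the trajectory is a simple random walk that ignores the energy, and only the waiting times depend on it. This is a trapped random walk by construction. It ages for Derrida's random energy model (REM) [4, 6], and also for $p$-spin models, by work of Ben Arous, Bovier and Černý [3] and of Bovier and Gayrard [13].

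Dynamics whose trajectory feels the energy have been treated for the REM, where the energies are independent. After work of Mathieu and Mourrat [24], the Metropolis case was solved by Černý and Wassmer [17] and by Gayrard [21].

For $p$-spin models with such dynamics, slow mixing and shattering of the Gibbs measure are known [8, 20], and the validity of the trap picture has been examined numerically [2, 25]. The aging proved in [7] for the spherical $2$-spin model has a different mechanism, without barrier crossing. We know of no earlier proof of activated aging for the Metropolis or heat-bath dynamics of a $p$-spin model.

There are two obstacles. First, the escape time from a deep well is known only up to a factor exponential in $N$, because the escape routes cross a glassy region. The arcsine law, in contrast, concerns ratios of times of order one. Second, the Hamiltonian is a polynomial of degree $p$, so its values on a Hamming ball of radius $p$ determine it everywhere. There is no fresh randomness with which to show that a walk leaving one deep well is not led straight into another.

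We deal with the first obstacle by never computing an escape time. We define it through an effective resistance and study its derivative as the well is deepened. Gaussian integration by parts, used in the spirit of the equilibrium identities of [1, 22], then forces the trap depths to follow a power law.

For the second obstacle, we measure the total interaction between distinct traps by a quadratic form in the Green function. We show that it satisfies a contracting differential inequality in the logarithm of the time scale. This turns an exponentially large a priori bound into a vanishing one. The main tool is a pair of inequalities for truncated Green functions, valid in any electrical network.

The accelerated chain that we use is adapted from [17, 24], the canonical paths from [19], and the description of a well by its mass and capacity from [14].

## 2. Statement of results

We first define the model and the limiting law. Let $\Sigma_N=\{-1,1\}^N$, and let $R(x,y)=N^{-1}\sum_i x_iy_i$ be the overlap.

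**Definition 2.1 ($p$-spin model [18]).** Let $J=(J_{i_1\dots i_p})$ be i.i.d. standard Gaussian variables under $\mathbb P$, and set
$$H(x)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^N J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}.$$
Thus $\mathbb E H(x)H(y)=NR(x,y)^p$. At inverse temperature $\beta>0$, the Gibbs weight of $x$ is $w(x)=e^{\beta H(x)}$.

**Definition 2.2 (Glauber dynamics).** Let $\varphi:\mathbb R\to(0,\infty)$ be nondecreasing, with $\varphi(s)=e^s\varphi(-s)$. Given $J$, let $X$ be the continuous-time Markov chain that starts from the uniform distribution and jumps from $x$ to each neighbor $y$ at rate $\varphi(\beta H(y)-\beta H(x))$. Its law is denoted by $P^J$.

The Metropolis dynamics is $\varphi(s)=1\wedge e^s$. The heat-bath dynamics is $\varphi(s)=e^s/(1+e^s)$.

**Definition 2.3 (Arcsine law).** For $\alpha\in(0,1)$, let $\xi$ be a Beta$(\alpha,1-\alpha)$ random variable. Its distribution function is
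$$\mathrm{Asl}_\alpha(v)=\frac{\sin\alpha\pi}{\pi}\int_0^v u^{\alpha-1}(1-u)^{-\alpha}\,du .$$

Throughout the paper we fix $\beta>0$, $\varphi$, and a deterministic sequence of times $t_N$ such that
$$\frac{\log t_N}{N}\to\gamma,\qquad 0<\gamma<\min\{\beta^2,\ \beta\sqrt{2\log2}\}.$$
We set $\alpha=\gamma/\beta^2$.

### 2.1. Aging theorems

For $\theta>0$ and $q\in(0,1)$, let
$$\Pi_{N,p}(\theta,q)=P^J\big(|R(X_{t_N},X_{(1+\theta)t_N})|\ge q\big).$$

**Theorem 2.4.** *For every $\theta>0$ and $q\in(0,1)$,*
$$\lim_{p\to\infty}\ \limsup_{N\to\infty}\ \mathbb E\,\Big|\Pi_{N,p}(\theta,q)-\mathrm{Asl}_\alpha\Big(\frac1{1+\theta}\Big)\Big|=0 .$$

The limit $N\to\infty$ is taken first. In particular, given $\theta<\theta'$, every sufficiently large *fixed* $p$ satisfies
$$0<\liminf_N\mathbb E\Pi_{N,p}(\theta',q)\le\limsup_N\mathbb E\Pi_{N,p}(\theta',q)<\liminf_N\mathbb E\Pi_{N,p}(\theta,q)\le\limsup_N\mathbb E\Pi_{N,p}(\theta,q)<1 .$$

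We deduce Theorem 2.4 from the following result.

**Theorem 2.5.** *Let $p=p_N\to\infty$, arbitrarily slowly, with $p_N\le\sqrt N$. Then, in $\mathbb P$-probability:*

*(i) $\Pi_{N,p_N}(\theta,q)\to\mathrm{Asl}_\alpha(1/(1+\theta))$ for all $\theta>0$ and $q\in(0,1)$;*

*(ii) $P^J(|H(X_{t_N})/N-\gamma/\beta|>\eta)\to0$ for all $\eta>0$.*

### 2.2. Convergence of the clock process

Define conductances between neighbors, and a truncated Gibbs weight, by
$$\omega(x,y)=w(x)\varphi(\beta H(y)-\beta H(x)),\qquad m(x)=1\wedge e^{N^{2/3}}w(x).$$
Let $Y$ be the chain with jump rates $\omega(x,y)/m(x)$, started from the uniform distribution, and let
$$S(t)=\int_0^t\frac{w(Y_s)}{m(Y_s)}\,ds$$
be its clock. We may then take $X_t=Y_{S^{-1}(t)}$. Let $V^\alpha$ be the stable subordinator with $Ee^{-sV^\alpha_t}=e^{-ts^\alpha}$.

**Theorem 2.6.** *Let $p_N$ be as in Theorem 2.5. There are $J$-measurable numbers $b_N$, with $N^{-1}\log b_N\to\gamma^2/(2\beta^2)$ in probability, for which the following convergences hold jointly in $P^J$-distribution, in $\mathbb P$-probability.*

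*(i) The process $(S(b_Nt)/t_N)_{t\ge0}$ converges to $V^\alpha$ in the $M_1$-topology.*

*(ii) For any $0<s_1<\dots<s_n$ and $i<j$, the overlap $|R(X_{s_it_N},X_{s_jt_N})|$ converges to the indicator that the range of $V^\alpha$ avoids $[s_i,s_j]$.*

**Remark 2.7.** If $\beta\ge\sqrt{2\log 2}$, the range of $\gamma$ cannot be extended past its upper endpoint. Indeed, Lemma 3.1 below bounds the relaxation time of $X$, and hence its mixing time, by $\exp(\beta\sqrt{2\log2}\,N+o(N))$.

**Remark 2.8.** We do not prove that $\Pi_{N,p}$ converges for fixed $p$, and we say nothing about small $p$. For fixed $p$ the saddles should lie at an energy proportional to $N$, so one expects a $p$-dependent correction to $\alpha$.

The paper is organized as follows. Section 3 defines the depths of the traps and gives estimates on the exponential scale. Section 4 identifies the distribution of the depths. Section 5, the core of the proof, shows that distinct traps do not interact. Section 6 proves the three theorems. The Appendix lists the standard facts that we use.

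## 3. The trapping landscape

From now on $p=p_N$ is as in Theorem 2.5, and $N$ is large. Constants $c,C>0$ do not depend on $N$ and may change from line to line.

### 3.1. The network

If $p$ is odd, let $\Omega=\Sigma_N$. If $p$ is even, then $H(-x)=H(x)$, and $X$ and $Y$ project to chains with the same rates on the quotient graph $\Sigma_N/\{\pm1\}$. In that case $\Omega$ is this quotient, so that $-x=x$.

In both cases $|R|$ and $\rho(x,y):=R(x,y)^p$ are well defined on $\Omega\times\Omega$. With the unit vectors $v_x=N^{-p/2}x^{\otimes p}$, we have
$$\rho(x,y)=v_x\cdot v_y,\qquad H(x)=\sqrt N\,J\cdot v_x .$$

We use the scales
$$\delta=p^{-1/40},\qquad \varepsilon=\delta^5,\qquad r=\varepsilon^3,\qquad \kappa=e^{-\varepsilon N}.$$
Let $B(x)$ and $B^+(x)$ be the balls in $\Omega$ with center $x$ and radii $rN$ and $2rN$, and write $|B|$, $|B^+|$ for their sizes. The following facts are used repeatedly.

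- We have $|B^+|=e^{o(\varepsilon^2N)}$ and $N^{2/3}=o(\varepsilon N)$. A factor $e^{-c\delta^4N}$ absorbs every fixed power of $N|B^+|/\kappa$.
- If $y$ is at distance at least $rN/2$ from both $x$ and $-x$, then $|\rho(x,y)|\le e^{-pr}=o(\delta)$.
- The function $\rho(x,\cdot)$ changes by at most $2p/N=o(\delta)$ along an edge.

The conductance $\omega(x,y)$ is a symmetric, nondecreasing function of $(w(x),w(y))$, homogeneous of degree one. Hence
$$\varphi(0)\,(w(x)\wedge w(y))\le\omega(x,y)\le\varphi(0)\,(w(x)\vee w(y)).\tag{3.1}$$
Write $(f,f')=\sum_xf(x)f'(x)$ and $Lf(x)=\sum_{y\sim x}\omega(x,y)(f(x)-f(y))$.

We add a cemetery vertex, joined to each $x$ by an edge of conductance $\kappa m(x)$. All functions vanish at the cemetery, and sums over edges $e$ include the new edges. The energy and the Green function are
$$\mathcal E(f,f')=\sum_e\omega_e\nabla f(e)\nabla f'(e)=(f,(L+\kappa m)f'),\qquad G=(L+\kappa m)^{-1}.$$
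We write $G_x=G(x,\cdot)$ and $\bar m=m/m(\Omega)$.

**Lemma 3.1.** *With probability tending to one:*

*(i) $\max|H|\le\sqrt{2\log2}\,N$, $m(\Omega)=(1-o(1))|\Omega|$, and $\bar m$ is within $o(1)$ of the uniform law in total variation;*

*(ii) $G(x,x)\ge\kappa^{1/2}$ for all $x$;*

*(iii) $\sum_xm(x)(f(x)-(\bar m,f))^2\le\kappa^{-1/2}(f,Lf)$ for all $f$.*

*Proof.* Part (i) follows from a union bound and Markov's inequality, since $\mathbb P(m(x)<1)\to0$. For the other parts, put $k=\lceil1/r\rceil$ and $\varepsilon'=\varepsilon/(4\beta)$. Note that $k\varepsilon^2\to\infty$ and $k\log N=o(N)$.

(ii) Let $n_0=\lfloor rN/(2k)\rfloor$. For $1\le j\le k$, the $j$th *shell* of $x$ is the set of points at distance $jn_0$ or $jn_0+1$ from $x$. Points of different shells satisfy $\rho\le e^{-pr^2/2}\le1/k$. By (A.4), the probability that for some $x$ every shell contains a point with $H\ge\varepsilon'N$ is at most
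$$2^N|B|^ke^{-k\varepsilon'^2N/4}=o(1).$$
Outside this event, each $x$ has a shell $j$ on which $w\le\kappa^{-1/4}$. By (3.1), the indicator of the ball of radius $jn_0$ then has energy at most $CN|B|\kappa^{-1/4}\le\kappa^{-1/2}$. Now apply (A.2).

(iii) We may work on $\Sigma_N$, lifting $f$ if $p$ is even. Let $x$ and $y$ differ in $n$ coordinates, with $N/4\le n\le3N/4$. Arrange these coordinates cyclically and put $n_1=\lfloor n/k\rfloor$. For $1\le j\le k$, the $j$th path from $x$ to $y$ flips them in cyclic order, starting at position $jn_1$. Call a point of such a path *low* if
$$H<\min\{H(x),H(y),0\}-\varepsilon'N$$
at that point.

Suppose that every path $j$ contains a low point $y_j$, reached after $d_j$ steps. At least $k/3$ of the indices fall into one of the following classes.

- *$d_j\le n_1$.* Then $H(y_j)-\rho(x,y_j)H(x)<-\varepsilon'N$. The flipped sets are disjoint, and $0\le1-2(d_i+d_j)/N\le(1-2d_i/N)(1-2d_j/N)$. These Gaussian variables therefore have nonpositive covariances.
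- *$d_j\ge n-n_1$.* The same holds with $y$ in place of $x$.
- *$n_1<d_j<n-n_1$.* Then $H(y_j)<-\varepsilon'N$. The arc flipped at $y_j$ contains the $n_1$ positions starting at $jn_1$, and none of the $n_1$ positions before it. The arc of another $y_i$ either contains all of the latter or none of the former. So $y_i$ and $y_j$ are at a distance between $n_1$ and $3N/4$, and $\rho(y_i,y_j)\le1/k$.

By (A.4), each choice of $x,y$, the class, the indices and the $d_j$ has probability at most $e^{-k\varepsilon'^2N/12}$. There are at most $5^N$ choices. With high probability, every pair $x,y$ therefore has a path without low points.

On this path, $\omega_e\ge c\kappa^{1/4}e^{-N^{2/3}}m(x)m(y)$. By Cauchy–Schwarz,
$$m(x)m(y)(f(x)-f(y))^2\le CN\kappa^{-1/4}e^{N^{2/3}}\sum_{j\le k}\ \sum_{e\in\text{path }j}\omega_e|\nabla f(e)|^2 .$$
An edge is used by at most $2k2^N$ triples $(x,y,j)$, because the edge, $j$ and the set of differing coordinates leave two choices for $x$.

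Let $\mathcal V$ be the left side of (iii). The sum of $m(x)m(y)(f(x)-f(y))^2$ over all pairs is $2m(\Sigma_N)\mathcal V$. Pairs with $n\notin[N/4,3N/4]$ contribute $o(2^N)\mathcal V$. Summing the last display over the other pairs gives (iii). $\square$

### 3.2. Depths of traps

We probe the landscape with a Laplace parameter $\lambda=e^{-\ell}$, where
$$|\ell-\log t_N|\le2\delta N .\tag{3.2}$$
All estimates in Sections 3 and 4 are uniform in this range. The corresponding energy level is $h=\ell/(\beta N)$. It tends to $\alpha\beta\in(0,\beta\wedge\sqrt{2\log2})$.

**Definition 3.2 (Depth).** For $x\in\Omega$, let
$$g(x)=G(x,x)+\kappa,\qquad M(x)=\sum_{y\in B(x)}w(y),\qquad T(x)=g(x)M(x).$$
We call $T(x)$ the *depth* at $x$. We also set
$$u(x)=\frac1{1+\lambda T(x)},\qquad a(x)=\lambda w(x)u(x),\qquad A=\sum_xa(x),\qquad\pi=\frac aA .$$

We add a subscript $\lambda$ when needed. For $x$ near the bottom of a deep well, $T(x)$ should be thought of as the lifetime of the well. The measure $\pi$ will turn out to approximate the law of $X$ at an exponential time of rate $\lambda$.

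For every $b\in[0,\beta]$,
$$a(x)\le\bar a(x):=\lambda w(x)\wedge\kappa^{-1}\le\kappa^{-1}e^{b(H(x)-hN)} .\tag{3.3}$$
In particular $a\le m/\kappa$, so (A.1) gives
$$Ga\le\kappa^{-2}.\tag{3.4}$$

**Definition 3.3 (Regular point).** A point $x$ is *regular* if
$$|H(x)-hN|\le\delta^2N\quad\text{and}\quad|H(y)-\rho(x,y)H(x)|\le\delta^2N\ \text{ for all }y\in B^+(x).$$

Define
$$z=\kappa^4|\Omega|e^{-h^2N/2},\qquad\Theta=\frac1z\sum_{x\text{ irregular}}(1+|H(x)|)\,\bar a(x).$$
Note that $z$ is deterministic and $z\ge e^{cN}$.

**Lemma 3.4.** *(i) $\mathbb E\Theta\le e^{-\delta^4N/4}$.*

*(ii) With probability tending to one, $\kappa^{-1/2}z\le A\le\kappa^{-6}z$.*

*(iii) $\pi\otimes\pi(|R|\ge\delta)\to0$ in probability.*

*Proof.* (i) The density of $H(x)$ at $hN+s$ is at most $e^{-h^2N/2-hs}$. At that value, (3.3) gives $\bar a(x)\le\kappa^{-1}e^{hs-c|s|}$. The variables $H(y)-\rho(x,y)H(x)$ are independent of $H(x)$ and have variance at most $N$. Hence
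$$\mathbb E\Theta\le\kappa^{-5}\int(1+hN+|s|)e^{-c|s|}\Big(\mathbf 1_{\{|s|>\delta^2N\}}+2|B^+|e^{-\delta^4N/2}\Big)ds\le e^{-\delta^4N/4}.$$

(ii) Taking $b=h$ in (3.3) gives $\mathbb EA\le\kappa^{-5}z$, and the upper bound follows.

For the lower bound, let $\mathcal D=\{x:H(x)\ge hN\}$ and $\rho_+=\rho(x,y)\vee0$. Exponential moments with $b=h/(1+\rho_+)$ give
$$\max\big\{\mathbb P(x,y\in\mathcal D),\ \kappa^2\,\mathbb E\bar a(x)\bar a(y)\big\}\le e^{-h^2N}\exp\Big(\frac{h^2N\rho_+}{1+\rho_+}\Big).$$
The proportion of pairs in $\Sigma_N$ with overlap $t$ is at most $e^{-NI(t)}$, where $I(t)\ge t^2/2$ and $I(t)\uparrow\log2$ as $|t|\uparrow1$. Fix $t_0<1$ with $I(t_0)>h^2/2+c$. For $|t|\ge t_0$ use $\rho_+/(1+\rho_+)\le1/2$, and for $|t|<t_0$ use $h^2|t|^p\le t^2/4$. For every $s\in(0,1)$ this yields
$$\sum_{|R(x,y)|\ge s}\max\big\{\mathbb P(x,y\in\mathcal D),\ \kappa^2\,\mathbb E\bar a(x)\bar a(y)\big\}\le CN|\Omega|^2e^{-h^2N-cs^2N}.\tag{3.5}$$

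If $|R(x,y)|<N^{-1/4}$, then $|\rho(x,y)|\le N^{-2}$. Comparing Gaussian densities on $[hN,10N]^2$ gives $\mathbb P(x,y\in\mathcal D)\le(1+o(1))\mathbb P(x\in\mathcal D)^2$. By (3.5) with $s=N^{-1/4}$ and Chebyshev's inequality, with high probability
$$|\mathcal D|\ge cN^{-1/2}|\Omega|e^{-h^2N/2}.$$

The set $\mathcal D'=\{\lambda w\ge1/\kappa\}$ has expected size at most $\kappa^{h/\beta}|\Omega|e^{-h^2N/2}$. So, with high probability, $B(x)\cap\mathcal D'=\emptyset$ for at least half of the points $x\in\mathcal D$. Such a point has $\lambda w(x)\ge1$, $\lambda M(x)\le|B|/\kappa$ and, by (A.1), $g(x)\le2/\kappa$. Thus $a(x)\ge\kappa^3$, and $A\ge\kappa^3|\mathcal D|/2\ge\kappa^{-1/2}z$.

(iii) This follows from (ii) and from (3.5) with $s=\delta$. $\square$

### 3.3. Deepening a trap

Let $\partial_x=N^{-1/2}v_x\cdot\nabla_J$. Then $\partial_xH(y)=\rho(x,y)$, so $\partial_x$ is the derivative with respect to deepening the well at $x$.

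The conductances are locally Lipschitz in $J$. Almost surely,
$$\partial_x\log\omega_e=\beta\rho(x,e),\qquad \rho(x,e):=v_x\cdot v_e,$$
for vectors $v_e$ that do not depend on $x$ and satisfy $|v_e|\le1$. For $e=\{y,y'\}\subset\Omega$, the vector $v_e$ is a convex combination of $v_y$ and $v_{y'}$, by monotonicity and homogeneity of $\omega$. For the cemetery edge at $y$, it is $v_y\mathbf 1_{\{m(y)<1\}}$. Differentiating the inverse matrix gives
$$\partial_xG(y,y')=-\beta\sum_e\rho(x,e)\,\omega_e\nabla G_y(e)\nabla G_{y'}(e).\tag{3.6}$$

Define the *well* of $x$, and the set of edges strongly affected by $\partial_x$, by
$$W(x)=\{y:\rho(x,y)\ge\delta/2\},\qquad\mathcal N(x)=\{e:|\rho(x,e)|>\delta\}.$$
The well is a ball around $x$ of radius at most $rN/2$.

**Lemma 3.5.** *Let $x$ be regular. The following hold with deterministic error terms.*

*(i) $|G(x',y)-G(x',x)|\le e^{-c\delta N}$ for all $y\in W(x)$ and $x'\in\Omega$. Moreover, $M(x)=(1+o(1))w(W(x))$ and $\lambda T(x)\le e^{C\delta^2N}$.*

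*(ii) If $y$ is regular, then $\sum_{e\in\mathcal N(x)}\omega_e|\nabla G_y(e)|^2\le e^{-c\delta N}$.*

*(iii) If $y\in B(x)$ is regular, then $y\in W(x)$ and*
$$T(y)=(1+o(1))T(x),\qquad\partial_x\log T(y)=\beta+o(1),\qquad\partial_x\log a(y)=\beta u(x)+o(1).$$
*Consequently,*
$$g(x)\sum_{y\in B(x)\text{ regular}}a(y)\le(1+o(1))(1-u(x)).\tag{3.7}$$

*(iv) If $y\notin B(x)$ is regular, then $|\rho(x,y)|\le\delta$ and $\partial_x\log a(y)=o(1)$.*

*Proof.* (i) On $W(x)$ we have $H\ge c\delta N$. So every edge inside $W(x)$ has $\omega_e\ge e^{c\delta N}$, and (A.3) gives $|\nabla G_{x'}(e)|\le e^{-c\delta N}$. Summing along a geodesic proves the first claim.

Regularity also gives
$$w\big(\{y\in B^+(x):\rho(x,y)<1-\delta\}\big)\le e^{-c\delta N}w(x),\tag{3.8}$$
which proves the second claim. The third follows from $g(x)\le2/\kappa$ and from $H\le(h+2\delta^2)N$ on $B(x)$.

(ii) The set $\mathcal N(x)$ has at most $CN|B|$ edges, and they are of two kinds. An edge of the first kind has both endpoints in $W(x)$. It satisfies $\omega_e|\nabla G_y(e)|^2\le1/\omega_e\le e^{-c\delta N}$ by (A.3). Cemetery edges at points of $W(x)$ do not occur, since there $v_e=0$.

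The second kind occurs only for odd $p$. Such an edge lies inside $-W(x)$ or joins $-W(x)$ to the cemetery. As $H\le-c\delta N$ on $-W(x)$, it has $\omega_e\le e^{-c\delta N}$, while $|\nabla G_y(e)|\le G(y,y)\le1/\kappa$. This proves (ii).

From (ii), (3.6) and $\mathcal E(G_y,G_y)=G(y,y)$, we obtain
$$|\partial_x\log g(y)|\le\beta\delta+\beta\kappa^{-1}e^{-c\delta N}=o(1)\qquad\text{for every regular }y.\tag{3.9}$$

(iii) We have $(h-\delta^2)N\le H(y)\le\rho(x,y)H(x)+\delta^2N$. Hence $\rho(x,y)=1-o(1)$ and $y\in W(x)$. By (i), $g(y)=(1+o(1))g(x)$.

Also $W(x)\subset B(y)\subset B^+(x)$. So (3.8) gives $M(y)=(1+o(1))M(x)$ and $\partial_x\log M(y)=\beta+o(1)$. The three estimates now follow from (3.9) and the identity
$$\partial_x\log a(y)=\beta\rho(x,y)-(1-u(y))\,\partial_x\log T(y).\tag{3.10}$$
For (3.7), use $u(y)=(1+o(1))u(x)$ and $\lambda T(x)u(x)=1-u(x)$.

(iv) On $B^+(x)\setminus B(x)$, and on $-B^+(x)$ if $p$ is odd, we have $H\le C\delta N$. So $y\notin\pm B^+(x)$, and $|\rho(x,\cdot)|\le\delta$ on all of $B(y)$. Conclude by (3.9) and (3.10). $\square$

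## 4. Distribution of the depths

**Proposition 4.1.** *The law of $u$ under $\pi$ converges weakly to that of $\xi$, in probability.*

To avoid small denominators, we normalize by $Z=A+z$. For $F:\Omega\to\mathbb R$, set
$$\langle F\rangle=\frac1Z\sum_xa(x)F(x).$$
By Lemma 3.4, $\langle1\rangle=A/Z\to1$ in probability. If $F$ depends on $J$, we write $\partial F$ for the function $x\mapsto\partial_x(F(x))$.

Call a functional $\Psi$ of $H$ *tame* if it is $C$-Lipschitz for the supremum norm. Changing $H$ by at most $s$ changes each conductance by a factor in $[e^{-\beta s},e^{\beta s}]$. The same then holds for the quadratic form $G$. It follows that $\log T(y)$, $u(y)$, $\log a(y)$, $\log Z$ and $\log(a,Ga)$ are tame.

Let $\Psi$ be tame and $|F|\le\kappa^{-2}$. Then $\langle F\,\partial\Psi\rangle$ is the derivative of $\Psi$ in the direction $Z^{-1}\sum_xa(x)F(x)\rho(x,\cdot)$. This function has supremum norm at most $\delta\langle|F|\rangle+2|B|\kappa^{-3}/z$. Therefore
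$$|\langle F\,\partial\Psi\rangle|\le o(1)\,(1+\langle|F|\rangle).\tag{4.1}$$

**Lemma 4.2.** *Let $|F|\le\kappa^{-2}$. Assume that each $F(x)$ is locally Lipschitz in $J$, with a gradient of at most exponential growth. Then*
$$\mathbb E\langle(u-\alpha)F\rangle+\beta^{-1}\mathbb E\langle\partial F\rangle=o(1)\,(1+\mathbb E\langle|F|\rangle).$$

*Proof.* Gaussian integration by parts reads $\mathbb E[H(x)\Psi]=N\,\mathbb E[\partial_x\Psi]$. Apply it to $\Psi=a(x)F(x)/Z$ and sum over $x$:
$$\mathbb E\big\langle F\,(\partial\log a-H/N)\big\rangle+\mathbb E\langle\partial F\rangle=\mathbb E\langle F\,\partial\log Z\rangle .$$
The right side is controlled by (4.1). At a regular point, $\partial\log a-H/N=\beta(u-\alpha)+o(1)$, by Lemma 3.5(iii) with $y=x$. Making the same replacement at irregular points costs at most $C\kappa^{-2}\mathbb E\Theta=o(1)$. $\square$

*Proof of Proposition 4.1.* For an integer $j\ge0$, let
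$$\Delta_j=\langle(j+1)u^{j+1}-(j+\alpha)u^j\rangle .$$
This functional is bounded and tame. Take $F=u^j\Delta_j$. At regular points, $\partial u=-\beta u(1-u)+o(1)$. Together with (4.1), this gives
$$\beta^{-1}\langle\partial F\rangle=-j\Delta_j\langle u^j(1-u)\rangle+o(1)+O(\Theta).$$
Lemma 4.2 now says that $\mathbb E\Delta_j^2\to0$. Since $\langle1\rangle\to1$, induction on $j$ shows that, in probability,
$$\langle u^j\rangle\to\frac{\alpha(\alpha+1)\cdots(\alpha+j-1)}{j!}=E\xi^j .$$
As $0\le u\le1$, convergence of the moments suffices. $\square$

## 5. Absence of interaction between traps

**Proposition 5.1.** *If $|\ell-\log t_N|\le\delta N$, then in probability*
$$\frac{(a,Ga)}A\to1-\alpha,\qquad\frac1A\sum_x\sum_{y\notin B(x)}a(x)G(x,y)a(y)\to0 .$$

Set $U=Ga$ and $Q=\langle U\rangle$. Then $\mathcal E(U,U)=(a,Ga)=QZ$, and $Q\le\kappa^{-2}$ by (3.4). We will derive a differential inequality for $\mathbb EQ$ as a function of $\ell$.

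This requires a bound on the derivative of $G(x,y)$ for distant $x$ and $y$. The difficulty is that $\log G(x,y)$, unlike $\log G(x,x)$, need not be tame. We therefore split
$$G_x^-=G_x\wedge\delta g(x),\qquad G_x^+=G_x-G_x^- .$$
The low parts will be controlled through their positivity and the near-orthogonality of the vectors $v_x$. The high parts can be bounded in absolute value.

**Lemma 5.2.** *For all $x,y\in\Omega$,*
$$0\le\mathcal E(G_x^-,G_y^-)\le G(x,y)\wedge\delta g(x),\tag{5.1}$$
$$\sum_e\omega_e|\nabla G_x^+(e)|\,|\nabla G_y^+(e)|\le\frac2\delta\,G(x,y).\tag{5.2}$$

*Proof.* The function $G_x^-$ is a minimum of two superharmonic functions, so $(L+\kappa m)G_x^-\ge0$. Thus $\mathcal E(G_x^-,f)$ is nondecreasing in $f$. Since $0\le G_y^-\le G_y$ and $\mathcal E(G_x^-,G_y)=G_x^-(y)$, we get (5.1).

Let $e^-$ and $e^+$ be the endpoints of $e$. The identity
$$\sum_e\omega_e\big(f'(e^-)+f'(e^+)\big)|\nabla f(e)|^2=2\mathcal E(f,ff')-\mathcal E(f^2,f')$$
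holds edge by edge for any $f$ and $f'$. With $f=G_y$ and $f'=G_x$, its right side equals $2G(y,y)G(x,y)-G(x,y)^2$.

If $\nabla G_x^+(e)\ne0$, then $G_x(e^-)+G_x(e^+)\ge\delta g(x)$. Hence
$$\sum_{e:\,\nabla G_x^+(e)\neq0}\omega_e|\nabla G_y^+(e)|^2\le\frac{2g(y)}{\delta g(x)}\,G(x,y).$$
The same bound holds with $x$ and $y$ exchanged. Cauchy–Schwarz over the edges where both gradients are nonzero gives (5.2). $\square$

**Lemma 5.3.** *Almost surely,*
$$\frac1Z\Big|\sum_{x,y}a(x)a(y)\,\partial_xG(x,y)\Big|\le o(1)(1+Q)+\beta\kappa^{-2}\Theta^{1/2}.$$

*Proof.* For a family of functions $(f_x)_{x\in\Omega}$, put
$$\Lambda(f)=\sum_xa(x)\sum_e\rho(x,e)\,\omega_e\nabla f_x(e)\nabla U(e).$$
By (3.6), the sum in the lemma is $-\beta\Lambda(G)$.

Since $\rho(x,e)=v_x\cdot v_e$, we can write
$$\Lambda(f)=\sum_e\omega_e\nabla U(e)\ v_e\cdot\sum_xa(x)\nabla f_x(e)\,v_x .$$
Cauchy–Schwarz and $|v_e|\le1$ then give
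$$\Lambda(f)^2\le QZ\sum_{x,y}a(x)a(y)\rho(x,y)\,\mathcal E(f_x,f_y).\tag{5.3}$$
We split $\Lambda(G)$ into four terms.

*Irregular $x$.* Take $f_x=G_x$ for irregular $x$, and $f_x=0$ otherwise. By (3.4), the sum in (5.3) is at most $\kappa^{-2}z\Theta$. So $|\Lambda(f)|\le\kappa^{-2}\Theta^{1/2}Z$.

*Regular $x$, low parts.* Take $f_x=G_x^-$ for regular $x$, and $f_x=0$ otherwise. By (5.1) and Lemma 3.5(iv), pairs with $y\notin B(x)$ contribute at most $\delta QZ$ to the sum in (5.3). By (5.1) and (3.7), pairs with $y\in B(x)$ contribute at most $2\delta Z$. So $|\Lambda(f)|\le\delta^{1/2}(1+Q)Z$.

*Regular $x$, high parts, edges outside $\mathcal N(x)$.* Here $|\rho(x,e)|\le\delta$. By Cauchy–Schwarz and (5.2), these terms contribute at most
$$\delta\,(QZ)^{1/2}\Big(\sum_e\omega_e\Big(\sum_xa(x)|\nabla G_x^+(e)|\Big)^2\Big)^{1/2}\le(2\delta)^{1/2}QZ .$$

*Regular $x$, high parts, edges in $\mathcal N(x)$.* An edge belongs to $\mathcal N(x)$ for at most $4|B|$ points $x$, and each of them has $a(x)\le1/\kappa$. Apply Cauchy–Schwarz over the pairs $(x,e)$, and use Lemma 3.5(ii) with $y=x$. The contribution is at most
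$$(e^{-c\delta N}Z)^{1/2}\,(4|B|\kappa^{-1}QZ)^{1/2}\le o(1)(1+Q)Z .$$
Adding the four bounds proves the lemma. $\square$

*Proof of Proposition 5.1.* The Green function does not depend on $\ell$. We have $\frac{d}{d\ell}\log a=-u$ and $\frac d{d\ell}\log z=-h/\beta=-\alpha+o(1)$. Therefore
$$\frac{dQ}{d\ell}=-(\alpha+o(1))Q-2\langle(u-\alpha)U\rangle+Q\langle u-\alpha\rangle .\tag{5.4}$$
We apply Lemma 4.2 to the last two terms.

First take $F$ to be the constant function $Q$. Since $\log Q$ is tame, (4.1) gives $|\langle\partial Q\rangle|\le o(1)Q$. Hence
$$\mathbb E\big[Q\langle u-\alpha\rangle\big]=o(1)(1+\mathbb EQ).\tag{5.5}$$

Next take $F=U$. We have
$$\langle\partial U\rangle=\frac1Z\sum_{x,y}a(x)a(y)\,\partial_xG(x,y)+\frac1Z\sum_{x,y}a(x)a(y)G(x,y)\,\partial_x\log a(y).$$
The first term is bounded by Lemma 5.3. In the second term there are three kinds of pairs.

- Pairs with an irregular member contribute at most $C\kappa^{-2}\Theta$, by (3.4).
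- Regular pairs with $y\notin B(x)$ contribute $o(1)Q$, by Lemma 3.5(iv).
- Regular pairs with $y\in B(x)$ contribute at most $\beta\langle u(1-u)\rangle+o(1)$, by Lemma 3.5(iii) and $G(x,y)\le g(x)$.

By Proposition 4.1, $\mathbb E\langle u(1-u)\rangle\to\alpha(1-\alpha)/2$. So Lemma 4.2 gives
$$-2\,\mathbb E\langle(u-\alpha)U\rangle\le\alpha(1-\alpha)+o(1)(1+\mathbb EQ).\tag{5.6}$$

For fixed $N$, both $Q$ and $dQ/d\ell$ are bounded, so we may differentiate under the expectation. Combining (5.4)–(5.6), we obtain, uniformly in the range (3.2),
$$\frac d{d\ell}\,\mathbb EQ\le-(\alpha-o(1))\,\mathbb EQ+\alpha(1-\alpha)+o(1).$$
Integrate this from $\ell-\delta N$ to $\ell$, using $Q\le\kappa^{-2}$ at the starting point. Since $\varepsilon=o(\delta)$,
$$\mathbb EQ\le\kappa^{-2}e^{-\alpha\delta N/2}+1-\alpha+o(1)=1-\alpha+o(1).\tag{5.7}$$

It remains to see that nearby pairs already account for all of this. Let $Q_0$ be the part of $Q$ coming from regular pairs with $y\in B(x)$. On the event of Lemma 3.1(ii), such pairs have $G(x,y)=(1+o(1))g(x)$ and $u(y)=(1+o(1))u(x)$. Thus
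$$Q_0=\frac{1+o(1)}Z\sum_{x\text{ regular}}a(x)\sum_{y\in B(x)\text{ regular}}u(x)g(x)\lambda w(y).$$
If irregular $y$ were included, the inner sum would equal $1-u(x)$. Each missing term is at most $1\wedge(2\lambda w(y)/\kappa)\le2\bar a(y)/\kappa$. So the missing terms change $Q_0$ by at most $C|B|\kappa^{-2}\Theta$.

By Proposition 4.1, $Q_0\to1-E\xi=1-\alpha$ in probability. Since $0\le Q_0\le Q$, Fatou's lemma and (5.7) give $\mathbb E(Q-Q_0)\to0$. Both claims follow, because $A/Z\to1$. $\square$

## 6. Convergence of processes

In this section $\lambda=s/t_N$, with $s>0$ fixed and rational. We realize the disorders for all $N$ on one probability space. By the subsequence criterion for convergence in probability, we may assume that the conclusions of Lemmas 3.1 and 3.4(ii)–(iii) and of Propositions 4.1 and 5.1 hold almost surely for all such $s$, and that $\Theta\to0$. We fix such a realization.

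We write $P_\nu$ for the law of the dynamics started from $\nu$. By Lemma 3.1(i), we may replace $P^J$ by $P_{\bar m}$.

The ratio $a_{s/t_N}/a_{1/t_N}$ equals $s/(u+s(1-u))$, where $u=u_{1/t_N}$. So the measures $\pi_\lambda$ for different $s$ are comparable up to constants, and
$$\frac{A_{s/t_N}}{A_{1/t_N}}\to E\,\frac{s}{\xi+s(1-\xi)}=s^\alpha.\tag{6.1}$$
Let $D_K=\{x:T(x)\le Kt_N\}$. Then
$$\lambda w\le(1+sK)a_\lambda\ \text{ on }D_K,\qquad\pi_\lambda(D_K)\to P\Big(\xi\ge\frac1{1+sK}\Big).\tag{6.2}$$
The last limit tends to $1$ as $K\to\infty$.

### 6.1. Exponential times

Place a Poisson process of rate $\kappa$ on the time axis of $Y$, independently of $Y$. The images of its points under $S$ are called *marks*. Given $X$, marks occur at rate $\kappa m(X_t)/w(X_t)$. Let $\tau$ be the first mark.

By Lemma 3.1, the relaxation time of $Y$ is at most $\kappa^{-1/2}$, and $\min\bar m\ge e^{-CN}$. So $Y$ has mixed by time $\kappa^{-3/4}$, and
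$$\max_x\|P_x(X_\tau\in\cdot)-\bar m\|_{TV}\to0.\tag{6.3}$$

Let $\zeta_\lambda$ be an independent exponential time of rate $\lambda$. Define
$$u^*(x)=P_x(\tau<\zeta_\lambda)=E_xe^{-\lambda\tau},\qquad a^*=\lambda wu^*,\qquad A^*=\sum_xa^*(x).$$
Then $(L+\kappa m+\lambda w)u^*=\kappa m$. It follows that
$$1-u^*=Ga^*,\qquad A^*=\kappa\,(m,1-u^*).\tag{6.4}$$

**Lemma 6.1.** *We have $\sum_x|a^*(x)-a(x)|=o(A)$.*

*Proof.* The matrix $\Gamma=G+(\lambda w)^{-1}$ is positive definite, and $\Gamma a^*=1$. Expanding $(a-a^*,\Gamma(a-a^*))\ge0$ gives
$$A^*\ge2A-(a,Ga)-(a,u)=(1-o(1))A,$$
by Propositions 4.1 and 5.1. It therefore suffices to show that $\sum_x(a^*(x)-a(x))_+=o(A)$.

By (6.4) and Lemma 3.1(ii), $a^*(x)\le\lambda w(x)\wedge G(x,x)^{-1}\le\bar a(x)$. So irregular points contribute at most $z\Theta=o(A)$.

Let $x$ be regular and $y\in W(x)$. Lemmas 3.1(ii) and 3.5(i) give $G(x,y)\ge(1-e^{-c\delta N})G(y,y)$. By (A.1), $G_x\ge(1-e^{-c\delta N})G_y$. Hence $u^*(y)\ge u^*(x)-e^{-c\delta N}$, by (6.4). Using (6.4) once more,
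$$1-u^*(x)\ge\sum_{y\in W(x)}G(x,y)\lambda w(y)u^*(y)\ge(1-o(1))\,\lambda T(x)\,\big(u^*(x)-e^{-c\delta N}\big)_+ .$$
Thus $u^*(x)\le(1+o(1))u(x)+e^{-c\delta N}$. Since $u(x)\ge e^{-C\delta^2N}$, we get $a^*(x)\le(1+o(1))a(x)$. $\square$

Let $f=(L+\lambda w)^{-1}\bar m$ and $\bar f=(\bar m,f)=(f,(L+\lambda w)f)$. Then $P_{\bar m}(X_{\zeta_\lambda}=x)=\lambda w(x)f(x)$.

**Lemma 6.2.** *We have $A\bar f\to1$ and $\|P_{\bar m}(X_{\zeta_\lambda}\in\cdot)-\pi_\lambda\|_{TV}\to0$.*

*Proof.* The quadratic functional
$$\mathcal I(F)=(F,(L+\lambda w)F)+\kappa\,(m,(1-F)^2)$$
is minimized by $u^*$, and $\mathcal I(u^*)=A^*$. By Lemma 3.1(iii), $\mathcal I(f/\bar f)\le(1+\kappa^{1/2})/\bar f$.

On the other hand, Cauchy–Schwarz gives
$$(\bar m,u^*)^2=(f,(L+\lambda w)u^*)^2\le\bar fA^*.$$
By (6.4), Lemma 6.1 and Lemma 3.4(ii),
$$(\bar m,1-u^*)=\frac{A^*}{\kappa\,m(\Omega)}\to0.\tag{6.5}$$
Together these give $A^*\le\mathcal I(f/\bar f)\le(1+o(1))/\bar f\le(1+o(1))A^*$. This proves the first claim. It also gives
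$$\sum_x\lambda w(x)\big(f(x)/\bar f-u^*(x)\big)^2\le\mathcal I(f/\bar f)-\mathcal I(u^*)=o(A).$$
By Cauchy–Schwarz, (6.2) and Lemma 6.1, we get $\sum_{D_K}|\lambda wf-\pi_\lambda|\to0$ for each $K$. Both $\lambda wf$ and $\pi_\lambda$ are probability measures, so letting $K\to\infty$ proves the second claim. $\square$

**Lemma 6.3.** *Let $\lambda=s/t_N$ and $\mu=s'/t_N$, and let $\zeta_\lambda,\zeta_\mu$ be independent. Let $\mathcal A$ be the event that $[\zeta_\lambda,\zeta_\lambda+\zeta_\mu]$ contains no mark. Under $P_{\bar m}$,*
$$|R(X_{\zeta_\lambda},X_{\zeta_\lambda+\zeta_\mu})|-\mathbf 1_{\mathcal A}\to0\ \text{ in probability},\qquad P_{\bar m}(\mathcal A)\to E\,\mathrm{Asl}_\alpha\Big(\frac{\zeta_\lambda}{\zeta_\lambda+\zeta_\mu}\Big).$$

*Proof.* By Lemma 6.2 and the Markov property, we may start from $\pi_\lambda$ and compare $X_0$ with $X_{\zeta_\mu}$. Then $\mathcal A=\{\zeta_\mu<\tau\}$.

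By Lemma 6.1, $P_{\pi_\lambda}(\mathcal A)=(\pi_\lambda,1-u_\mu)+o(1)$. By Proposition 4.1, this tends to
$$E\,\frac{s'(1-\xi)}{s'(1-\xi)+s\xi}=P\Big(\xi\le\frac{\zeta_\lambda}{\zeta_\lambda+\zeta_\mu}\Big),$$
where $\xi$ is independent of the two exponential times. This is the second claim.

We next show that the overlap is small on $\mathcal A^c$. The Markov property at $\tau$, (6.3) and Lemma 6.2 give, uniformly in $x$,
$$P_x\big(\mathcal A^c,\ |R(x,X_{\zeta_\mu})|\ge\delta\big)\le\pi_\mu(|R(x,\cdot)|\ge\delta)+o(1).$$
The average of the right side under $\pi_\lambda$ tends to zero by Lemma 3.4(iii).

It remains to show that $P_{\pi_\mu}(\mathcal A,\ X_{\zeta_\mu}\notin B(X_0))\to0$. Let $G^\mu=(L+\kappa m+\mu w)^{-1}$. Then $G^\mu\le G$ entrywise, and
$$P_x(\mathcal A,\ X_{\zeta_\mu}=y)=G^\mu(x,y)\,\mu w(y).$$
By (6.2) and Proposition 5.1, the points $y\in D_K\setminus B(x)$ contribute $o(1)$ for each $K$.

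For $y\notin D_K$, replace $\pi_\mu$ by $a^*_\mu/A_\mu$. By Lemma 6.1 this costs $o(1)$. Differentiating the equation for $u_\mu^*$ in $\mu$ gives
$$G^\mu a^*_\mu(y)=E_y[\mu\tau e^{-\mu\tau}]\le u^*_{\mu/2}(y).$$
These points therefore contribute at most $2a^*_{\mu/2}(D_K^c)/A_\mu+o(1)$. By Lemma 6.1 and (6.2), this vanishes as $N\to\infty$ and then $K\to\infty$. $\square$

### 6.2. Deterministic times

*Proof of Theorem 2.5.* We remove the exponential times by spectral calculus. In this proof $f$, $A$ and $\lambda$ refer to $s=1$, and $\|\cdot\|_w$ and $(\cdot,\cdot)_w$ are the norm and inner product of $L^2(w)$.

The operator $\mathcal L=t_Nw^{-1}L$ is self-adjoint and nonnegative on $L^2(w)$. The density $\psi_t(x)=P_{\bar m}(X_{tt_N}=x)/w(x)$ satisfies
$$\psi_t=\lambda(1+\mathcal L)e^{-t\mathcal L}f,\qquad\lambda\|f\|_w^2\le\bar f\le2/A .$$
So, for $t$ in a compact subset of $(0,\infty)$,
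$$\|\psi_t\|_w+\Big\|\frac{d\psi_t}{dt}\Big\|_w\le C\Big(\frac\lambda A\Big)^{1/2},\qquad\|\mathbf 1_{D_K}\|_w\le\Big(\frac{(1+K)A}\lambda\Big)^{1/2}.\tag{6.6}$$

It follows that the functions $t\mapsto P_{\bar m}(X_{tt_N}\in D_K)$ are locally Lipschitz on $(0,\infty)$, uniformly in $N$. By Lemma 6.2 and (6.2), their Laplace transforms converge. They therefore converge locally uniformly to the unique bounded continuous function $\chi_K$ with
$$\int_0^\infty se^{-st}\chi_K(t)\,dt=P\Big(\xi\ge\frac1{1+sK}\Big).$$
Uniqueness gives $\chi_K(t)=\chi_1(t/K)$. As $\chi_K$ is nondecreasing in $K$, the function $\chi_1$ is nonincreasing. Letting $s\to\infty$ shows that $\chi_1(0+)=1$. Hence, locally uniformly in $t$,
$$\lim_{K\to\infty}\lim_{N\to\infty}P_{\bar m}(X_{tt_N}\notin D_K)=0.\tag{6.7}$$

The irregular points of $D_K$ have total weight $w$ at most $(1+K)z\Theta/\lambda=o(A/\lambda)$. By (6.6), (6.7) and Cauchy–Schwarz, $X_{t_N}$ is regular with probability tending to one. This proves (ii).

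For (i), fix $j\in\{1,2\}$ and let
$$\mathcal C(t,t')=E_{\bar m}\,R(X_{tt_N},X_{(t+t')t_N})^{2j}.$$
We can write $R(x,y)^{2j}=\sum_i\phi_i(x)\phi_i(y)$ with $\sum_i\phi_i^2=1$, by taking the coordinates of $N^{-j}x^{\otimes2j}$. Restricted to the event $\{X_{(t+t')t_N}\in D_K\}$, the expectation defining $\mathcal C$ equals
$$\sum_i\big(\phi_i\psi_t,\ e^{-t'\mathcal L}(\phi_i\mathbf 1_{D_K})\big)_w .\tag{6.8}$$
By (6.6), Cauchy–Schwarz and $\|\mathcal Le^{-t'\mathcal L}\|\le1/t'$, this is locally Lipschitz on $(0,\infty)^2$, uniformly in $N$.

In view of (6.7), every subsequence of the functions $\mathcal C$ has a further subsequence converging locally uniformly to a continuous limit. Lemma 6.3 identifies the double Laplace transform of this limit. Therefore
$$\mathcal C(t,t')\to\mathrm{Asl}_\alpha\Big(\frac t{t+t'}\Big).$$
The limit is the same for $j=1$ and $j=2$, so $E_{\bar m}[R^2(1-R^2)]\to0$. Thus $|R(X_{tt_N},X_{(t+t')t_N})|$ converges in law to a Bernoulli variable with mean $\mathrm{Asl}_\alpha(t/(t+t'))$. Take $t=1$ and $t'=\theta$. $\square$

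*Proof of Theorem 2.4.* Suppose that the claim fails. Then there are $\eta>0$, integers $p_j\to\infty$, and an increasing sequence $N_j\ge p_j^2$, such that the expectation in the theorem exceeds $\eta$ at each $(N_j,p_j)$. Setting $p_N=p_j$ for $N_j\le N<N_{j+1}$ contradicts Theorem 2.5(i). $\square$

### 6.3. The clock process

*Proof of Theorem 2.6.* Set $b_N=m(\Omega)/A_{1/t_N}$. By Lemma 3.4(ii), $N^{-1}\log b_N\to\gamma^2/(2\beta^2)$.

(i) The operator $\mathcal H_\lambda=m^{-1}(L+\lambda w)$ is positive and self-adjoint on $L^2(\bar m)$. By the Feynman–Kac formula,
$$e^{-t\mathcal H_\lambda}F(x)=E_x[e^{-\lambda S(t)}F(Y_t)].$$
Let $\sigma_N$ and $\sigma_N^*$ be the spectral measures of $1$ and $u^*_\lambda$ for the operator $m(\Omega)A_\lambda^{-1}\mathcal H_\lambda$. By (6.5), they differ by $o(1)$ in total variation. By Lemmas 6.1 and 6.2,
$$\int v^{-1}\sigma_N(dv)=A_\lambda\bar f\to1,\qquad\int v\,\sigma^*_N(dv)\le\frac{\mathcal I(u_\lambda^*)}{A_\lambda}\to1.$$
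Any weak limit point $\sigma$ on $[0,\infty]$ is thus a probability measure with $\int(v+v^{-1})\,d\sigma\le2$. So $\sigma$ is the point mass at $1$.

With (6.1), this gives
$$e^{-tb_N\mathcal H_{s/t_N}}1\to e^{-ts^\alpha}\quad\text{in }L^2(\bar m).$$
These operators are contractions. Hence any finite product of them, applied to $1$, converges to the product of the limits. By the Markov property, the increments of $S(b_N\cdot)/t_N$ converge jointly to those of $V^\alpha$. For nondecreasing processes, this implies convergence in the $M_1$-topology [26, Chapter 12].

(ii) Fix $t,t'>0$. Write $R_N=|R(X_{tt_N},X_{(t+t')t_N})|$, and let $\mathcal A$ be the event that $[tt_N,(t+t')t_N]$ contains no mark.

Repeat the argument at (6.8), replacing $e^{-t'\mathcal L}$ by the killed semigroup $\exp(-t't_Nw^{-1}(L+\kappa m))$. By Lemma 6.3, it shows that $E_{\bar m}[R_N^2;\mathcal A]$ has the same limit as $E_{\bar m}R_N^2$. So $R_N\mathbf 1_{\mathcal A^c}\to0$ in probability.

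Since $V^\alpha$ is strictly increasing, (i) implies that $S^{-1}(\cdot\,t_N)/b_N$ converges, jointly with the clock, to the inverse of $V^\alpha$. On $\mathcal A$, the interval $[S^{-1}(tt_N),S^{-1}((t+t')t_N)]$ contains no point of the Poisson process of rate $\kappa$. As $\kappa b_N\to\infty$, its length on this event is $o(b_N)$ in probability.

Consider any joint subsequential limit of the clock and $R_N$. In it, the event that the overlap equals $1$ is almost surely contained in the event that the range of $V^\alpha$ avoids $[t,t+t']$. The first event has probability $\mathrm{Asl}_\alpha(t/(t+t'))$ by Section 6.2. The second has the same probability, by the classical arcsine law for stable subordinators [9, Chapter III]. So the two events coincide almost surely. Applying this to each pair $s_i<s_j$ proves (ii). $\square$

## Appendix: Networks and Gaussian vectors

We collect the standard facts used above; see [23, Chapter 2] for background on networks.

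The matrix $G$ is symmetric, and $G(x,y)m(y)$ is the expected time spent at $y$ by the chain $Y$, started at $x$ and killed at rate $\kappa$. This and the strong Markov property give
$$0\le G(x,y)\le G(x,x),\qquad\kappa\sum_yG(x,y)m(y)=1,\qquad G_x\ge\frac{G(x,y)}{G(y,y)}\,G_y .\tag{A.1}$$

By definition, $\mathcal E(G_x,f)=f(x)$. Cauchy–Schwarz then gives
$$f(x)^2\le G(x,x)\,\mathcal E(f,f).\tag{A.2}$$
Now take $f=\mathbf 1_{\{G_x>t\}}$, where $t$ is the smaller value of $G_x$ at the endpoints of an edge $e$. All terms of $\mathcal E(G_x,f)$ are nonnegative, and their sum is at most one. Hence
$$\omega_e|\nabla G_x(e)|\le1 .\tag{A.3}$$

Finally, let $\eta_1,\dots,\eta_n$ be jointly Gaussian and centered, with variances at most $N$ and pairwise covariances at most $N/n$. Their sum has variance at most $2nN$. So, for $s>0$,
$$\mathbb P(\eta_i\ge sN\text{ for all }i)\le e^{-ns^2N/4}.\tag{A.4}$$
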